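\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathsf F}
\newcommand{\Fr}{\mathsf F^{\rm reg}}
\newcommand{\Fs}{\mathsf F^{\rm sing}}
\newcommand{\D}{\mathsf D}
\newcommand{\T}{\mathcal T}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Mean-field limits beyond collisions]{Singular mean-field limits beyond collisions via optimal cluster decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first order systems of $N$ particles in $\R^d$ whose pair force has an antisymmetric singularity of size $|x-y|^{-s}$, $s\le d-1$, of any sign and direction. For Coulomb singularities in dimension $d\ge3$, Nguyen and Serfaty obtained the mean-field limit for a short time, and showed that particles may collide.

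We prove that (i) in dimension $3$ the Coulomb limit holds on the whole lifespan of the regular solution, however collisions are resolved, for well-prepared as well as independent initial positions; (ii) for $s<2$, Wasserstein convergence of the initial data is the only requirement, and the limit need only be bounded; (iii) independent initial positions are allowed for every $s<d-1$. Counterexamples show that (ii) fails for $s\ge2$, and that (i) fails in dimension $d\ge4$ for some collision rules.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem and context}
Let $x_1,\dots,x_N\in\R^d$ evolve by
\begin{equation}\label{ode}
\dot x_i=\frac1N\sum_{j\ne i}\F(x_i,x_j),
\end{equation}
where $\F(x,y)$ may blow up like $|x-y|^{-s}$, with $0\le s\le d-1$. The value $s=d-1$ is the Coulomb case. We ask whether the empirical measure $\mu_N^t=\frac1N\sum_i\delta_{x_i(t)}$ follows the solution of
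\begin{equation}\label{mf}
\partial_t\mu+\operatorname{div}\big((\F*\mu)\mu\big)=0,\qquad \F*\mu(x):=\int\F(x,y)\,d\mu(y),
\end{equation}
for as long as this solution remains regular. The main example is the attractive force $\F=-(x-y)/|x-y|^3$ in $\R^3$.

Lipschitz forces are covered by \cite{Dob}. Wasserstein methods reach $s<d-1$ when the particles are initially well separated \cite{Hau,CCH}. They allow independent initial positions for $s<\frac{d-2}2$, and for $s<\min(\frac{d-1}2,\frac{2d-3}3)$ if the force is non-attractive \cite{HS}. The modulated energy method \cite{Due,Ser,NRS} goes up to and past the Coulomb case, and handles bounded limits for point vortices \cite{Ros} and Coulomb gradient flows \cite{JQWZ}. It needs a repulsive potential and convergence of the initial energy. Entropy methods \cite{JW,BJW} reach attractive logarithmic potentials in the presence of noise. The duality method \cite{BDJ} gives propagation of chaos for a class of odd kernels with $s<\frac{d+2}2$, at the level of the Liouville equation rather than of individual trajectories.

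The closest work is that of Nguyen and Serfaty \cite{NS}, which needs neither a potential nor a sign. Let $\eta_*=N^{-1/d}$, let $\Phi^\eta$ be the Gaussian of width $\eta$, and let $\langle x\rangle=\sqrt{1+|x|^2}$. For the smooth densities considered there, their hypothesis on the data amounts to
\begin{equation}\label{NSdata}
\big\|\langle x\rangle^\gamma\,\Phi^\eta\star(\mu_N^0-\mu^0)\big\|_{L^\infty}\le C_0\frac{\eta_*}\eta\qquad\text{for }\eta\in[\eta_*,\eta_*^{1/3}],
\end{equation}
with $\gamma>d+2$. This bounds the number of particles in each ball of radius $\eta_*$, so it excludes independent positions. Under \eqref{NSdata} they prove convergence on the whole lifespan when $d\le2$, and also when $s<d-1$ given a further bound on close pairs. In the Coulomb case with $d\ge3$ they assume a separation of order $\eta_*$ and obtain convergence for a short time \cite[Theorem 3]{NS}. Classical solutions can then break down by collision \cite[Theorem 5]{NS}, and convergence up to the blow-up time of \eqref{mf} is left open \cite[\S5.4]{NS}.

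We settle this question in dimension $3$ for antisymmetric singularities. We also remove all preparation of the data when $s<2$.

\subsection{The multiscale metric and the proof method}
For $0<\eta<1$, let $\T_\eta$ be the set of $\eta^{-d-1}$-Lipschitz functions supported in some ball of radius $\eta$. For $\eta\ge1$, let $\T_\eta$ be the set of all $1$-Lipschitz functions. We put
\[
\D_t(\eta):=\sup_{\phi\in\T_\eta}\Big|\int\phi\,d(\mu_N^t-\mu^t)\Big| .
\]
Thus $\D_t(1)=W_1(\mu_N^t,\mu^t)$, while for $\eta<1$ the quantity $\D_t(\eta)$ measures the error on the density at resolution $\eta$. Following \cite{NS}, we control all scales above some $r$ at once, and we give up the finest ones at each time step.

The difficulty comes from pairs at distance less than $r$. After the usual symmetrization \cite{Sch}, their effect on $\sum_i\phi(x_i)$ is bounded by $\frac1N\sum|x_i-x_j|^{1-s}$. For $s>1$ this blows up at collisions. We therefore replace $\sum_i\phi(x_i)$ by a nearby functional, defined as a maximum over decompositions of the particles into clusters. Its gradient takes the same value on all the particles of a tight group, so the forces inside the group cancel. Maximality also forces particles with different gradients to be spaced at least like an arithmetic progression. With $n$ particles per cell, what remains is $\sum_{q\le n}q^{1-s}$, and hence the factor
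\begin{equation}\label{Lambda}
\Lambda(n):=1\ \text{ if } s<2,\qquad \Lambda(n):=\log (2n)\ \text{ if } s=2,\qquad \Lambda(n):=n^{s-2}\ \text{ if }s>2 .
\end{equation}
For the Coulomb force in $\R^3$ the loss is a single logarithm, which an Osgood argument absorbs.

Maximizing over cluster decompositions is an idea of Graf \cite{Graf} in $N$-body scattering. Our cost within a cell is the dual form of sum-of-norms clustering \cite{HJBV}. Centers of mass of clusters are a standard tool for point vortex collapse at fixed $N$, see \cite{DG}. What is needed here is a construction that is local in space and has the sharp dependence on $n$.

\subsection{Assumptions on $\F$ and notions of solution}
Throughout, $0\le s\le d-1$ and $\F=\Fr+\Fs$, where for $x\ne y$
\begin{align}
&|\Fr(0,0)|\le C_0,\qquad |\nabla_x^a\nabla_y^b\Fr|\le C_0\quad(1\le a+b\le2),\label{A1}\\
&|\nabla_x^a\nabla_y^b\Fs(x,y)|\le C_0\big(1+|x-y|^{-s-a-b}\big)\quad(a+b\le2),\label{A2}\\
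&|\Fs(x,y)+\Fs(y,x)|\le C_0.\label{A3}
\end{align}
This includes $\F=\mathbb M(x-y)/|x-y|^{s+1}$ for every matrix $\mathbb M$. Nothing is assumed on $\operatorname{div}\F$.

\begin{defi}
Let $\kappa\in[0,1]$. A \emph{$\kappa$-solution} of \eqref{ode} is a family of absolutely continuous paths such that, for a.e.\ $t$,
\[
\dot x_i=\frac1N\sum_{j\ne i}\big(\Fr(x_i,x_j)+f_{ij}\big)
\]
for some vectors $f_{ij}(t)$ satisfying, with $z_{ij}=|x_i-x_j|$,
\begin{equation}\label{rule}
|f_{ij}+f_{ji}|\le C_0,\qquad |f_{ij}-\Fs(x_i,x_j)|\le C_0\Big(\kappa+z_{ij}^{-s}\min\Big(1,\frac\kappa{z_{ij}}\Big)^2\Big)\ \text{ if }z_{ij}>0.
\end{equation}
\end{defi}

So below distance $\kappa$ the force may be replaced by any antisymmetric \emph{collision rule} of size $z_{ij}^{-s}$. Classical solutions are $0$-solutions, and so are solutions in which colliding particles stick together. Mollifying $\Fs$ in both variables at scale $\kappa$ produces global $\kappa$-solutions. So does the regularization used in \cite{NS}, under the assumptions made there, if $s\le1$ or if $\Fs$ is an odd convolution kernel. Our bounds are uniform as $\kappa\to0$ and $\D_t$ is lower semicontinuous, so they pass to the weak continuations obtained by vanishing regularization.

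\begin{defi}
A \emph{bounded solution} on $[0,T]$ is a weak solution of \eqref{mf} which is a $W_1$-continuous curve of probability densities, with $\langle x\rangle\mu^t$ bounded in $L^1\cap L^\infty$. It is \emph{regular} if $\mu^t$ and $\F*\mu^t$ are moreover Lipschitz in $x$, uniformly in $t$.
\end{defi}

The solutions considered in \cite{NS} for $s\le d-1$ are regular. Constants $C,c>0$ depend on $d,s,\gamma,C_0,T$ and the bounds on $\mu$. They never depend on $N$, on $\kappa$, or on the chosen $\kappa$-solution.

\subsection{Main results}
\begin{theo}[The Coulomb case in dimension $3$]\label{th1}
Let $d=3$, $s=2$, and let $\mu$ be a regular solution on $[0,T]$. There are $C,\ep_0>0$ such that every $\kappa$-solution with $N\ge C$ has the following properties.

\emph{(i)} Suppose that $\max(\eta_*,\kappa)\le r_0\le N^{-1/3+\ep_0}$ and that $\D_0(\eta)\le(r_0/\eta)^{1/2}$ for $\eta\in[r_0,1]$. Then $r:=\eta_*(2r_0/\eta_*)^C\le N^{-1/4}$, and
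\[
\D_t(\eta)\le(r/\eta)^{1/2}\qquad\text{for all }t\in[0,T],\ \eta\in[r,1].
\]
In particular $\sup_{t\le T}W_1(\mu_N^t,\mu^t)\le N^{-1/8}$.

\emph{(ii)} If \eqref{NSdata} holds and $\kappa\le\eta_*$, then (i) applies with $r_0=C\eta_*$, and for all $t\in[0,T]$ and $\eta\in[\eta_*,\eta_*^{1/3}]$,
\[
\|\Phi^\eta\star(\mu_N^t-\mu^t)\|_{L^\infty}\le C\frac{\eta_*}\eta\exp\Big(C\sqrt{\log(\eta/\eta_*)}\Big).
\]
\end{theo}

Part (ii) is the rate of \cite[Theorem 3]{NS}, without the spatial weight. It now holds on all of $[0,T]$ and needs no separation of the particles.

\begin{theo}[Arbitrary data for $s<2$]\label{th2}
Let $s<2$ and let $\mu$ be a bounded solution on $[0,T]$. There are $C,\alpha>0$ such that every $\kappa$-solution with $W_1(\mu_N^0,\mu^0)+\kappa\le1/C$ satisfies
\[
\sup_{t\le T}W_1(\mu_N^t,\mu^t)\le C\big(W_1(\mu_N^0,\mu^0)+\kappa\big)^\alpha .
\]
\end{theo}

This covers the Coulomb case in dimensions $1$ and $2$, and the whole sub-Coulomb range in dimension $3$. For example, identical point vortices converge to a Yudovich solution with $\langle x\rangle\mu\in L^1\cap L^\infty$ as soon as they do so initially in $W_1$, whatever their energy.

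\begin{theo}[Independent initial positions]\label{th3}
Let $d\ge3$ and $\kappa\le\eta_*$. Let the $x_i(0)$ be independent with law $\mu^0$, which has a finite second moment. With probability tending to $1$ as $N\to\infty$, every $\kappa$-solution issued from these points satisfies
\[
\sup_{t\le T}W_1(\mu_N^t,\mu^t)\le
\begin{cases}
C(\log N/N)^{1/d}&\text{if $s<d-1$ and $\mu$ is bounded,}\\
N^{-1/3}e^{C\sqrt{\log N}}&\text{if $d=3$, $s=2$ and $\mu$ is regular.}
\end{cases}
\]
\end{theo}

The exponent $1/d$ is optimal, since no $N$ points approximate a bounded density better than $cN^{-1/d}$.

These results all come from one estimate, which we state in two settings:
\begin{itemize}
\item[(R)] $\mu$ is regular, $\sigma=\frac12$ and $L(r)=1$;
\item[(B)] $\mu$ is bounded, $\sigma=1$, and $L(r)=1$ if $s<d-1$, $L(r)=\log(2/r)$ if $s=d-1$.
\end{itemize}
We say that $\mu_N^t$ is \emph{close at scale $r$} if $\D_t(\eta)\le(r/\eta)^\sigma$ for all $\eta\in[r,1]$. This property persists when $r$ is increased. We set
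\[
\Gamma(r):=L(r)+r^{d-1-s}\Lambda(Nr^d).
\]

\begin{theo}[Growth of the scale of closeness]\label{th4}
In either setting there is $C$ with the following property. If a $\kappa$-solution is initially close at scale $r_0\ge\max(\eta_*,\kappa)$, and if $r\in[Cr_0,1]$, then it is close at scale $r$ at all times $t\in[0,T]$ such that
\[
Ct\le\int_{r_0}^{r/C}\frac{d\ell}{\ell\,\Gamma(\ell)} .
\]
\end{theo}

In the Coulomb case with $d\ge4$, setting (R) with $r_0\simeq\eta_*$ gives convergence for a positive time independent of $N$, but no more.

\subsection{Optimality results}
Theorem \ref{th2} does not extend to $s\ge2$, even for a fixed kernel and classical solutions.

\begin{theo}\label{th5}
Let $2\le s\le d-1$ and $\F(x,y)=e_1\,\big((x-y)\cdot e_1\big)/|x-y|^{s+1}$. Let $\mu^0$ be a probability density with finite first moment. Along a sequence $N\to\infty$, there are global classical solutions of \eqref{ode} such that $W_1(\mu_N^0,\mu^0)\to0$, while $\int|x|\,d\mu_N^t\to\infty$ for every $t>0$.
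\end{theo}

For $s>2$ the time in Theorem \ref{th4} cannot be improved in order of magnitude.

\begin{theo}\label{th6}
Let $2<s\le d-1$, $\F=0$ and $C_0=1$. There are a stationary density $\mu\in C_c^\infty$ and $C,c>0$ such that, for $N=2^{dK}$ and every dyadic $r_0\in[\eta_*,\frac12]$, some $\eta_*$-solution satisfies $\D_0(\eta)\le Cr_0/\eta$ for $\eta\in[r_0,1]$, and
\[
W_1(\mu_N^t,\mu)\ge c\qquad\text{for all }t\ge\frac C{r_0^{d-1-s}\Lambda(Nr_0^d)} .
\]
For $r_0=\eta_*$, its initial positions are $\eta_*$-separated and satisfy \eqref{NSdata} with a constant independent of $N$.
\end{theo}

When $s=d-1\ge3$ and $r_0=\eta_*$, this is a failure of the limit at a time independent of $N$. Hence \emph{the Coulomb mean-field limit holds on the whole lifespan, for all forces and collision rules in our class, if and only if $d\le3$}.

\subsection{Further comments}
The collision rule in Theorem \ref{th6} depends on $N$ and on time. We do not decide whether convergence persists in dimension $d\ge4$ for a fixed rule, such as attractive Coulomb particles that stick together. We do not treat $s>d-1$.

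When $s\le1$, our assumptions on $\F$ are weaker than those of \cite{NS}. When $s>1$, \eqref{A3} is more restrictive, since \cite{NS} allows a symmetric part of size $|x-y|^{1-s}$. Such a term propels a pair at distance $z$ with a speed of order $z^{1-s}/N$, which is unbounded near a collision.

\section{Preliminary results and kernel estimates}
We write $\omega^t=\mu_N^t-\mu^t$ and $u=\F*\mu$, and often omit $t$.

\begin{lem}\label{lemD}
\emph{(i)} If $\eta\le\eta'\le1$, then $\D(\eta)\le(\eta'/\eta)^{d+1}\D(\eta')$.

\emph{(ii)} If $\eta<1$, then $\|\Phi^\eta\star\omega\|_{L^\infty}\le C\D(\eta)$.

\emph{(iii)} If $\eta\le1$, $\phi\in\T_\eta$, and $\Theta$, $\Theta^{-1}$ are $2$-Lipschitz, then $\phi\circ\Theta\in2^{d+2}\T_{2\eta}$.

\emph{(iv)} If $\D(\eta)\le C$ for $\eta\in[r,1]$, then $\mu_N(B(x,R))\le C'R^d$ for all $x$ and all $R\ge r$.
\end{lem}
\begin{proof}
Items (i) and (iii) follow from the definition. For (ii), a partition of unity at scale $\eta$ writes $\Phi^\eta(x-\cdot)$ as a sum of elements of $Ce^{-c|k|^2}\T_\eta$, $k\in\mathbb Z^d$. Item (iv) is trivial for $R\ge\frac12$. Otherwise, test with $(2R)^{-d-1}(2R-|\cdot-x|)_+$.
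\end{proof}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and let $\chi_\ell=\chi(|x-y|/\ell)$. Let $r\le\frac12$ be dyadic. Sums over $\ell$ will run over the dyadic numbers in $[2r,1]$. We decompose
\[
\F_{>r}:=\Fr+(1-\chi_r)\Fs=\sum_\ell\F_\ell,
\]
where $\F_\ell=(\chi_\ell-\chi_{\ell/2})\Fs$ for $\ell<1$, and $\F_1=\Fr+(1-\chi_{1/2})\Fs$.

\begin{lem}\label{lemK}
The fields $v_\ell=\F_\ell*\omega$ and $U=\F_{>r}*\mu$ satisfy
\[
\|v_\ell\|_{L^\infty}+\ell\|\nabla v_\ell\|_{L^\infty}\le C\ell^{d-s}\D(\ell),\qquad\|U-u\|_{L^\infty}\le Cr,\qquad\|\nabla U\|_{L^\infty}\le CL(r).
\]
\end{lem}
\begin{proof}
By \eqref{A1} and \eqref{A2}, the components of $\F_\ell(x,\cdot)$ and of $\ell\nabla_x\F_\ell(x,\cdot)$ belong to $C\ell^{d-s}\T_\ell$. This gives the first bound. Integrating \eqref{A2} against $\mu\in L^1\cap L^\infty$ gives
\[
|U-u|\le Cr^{d-s},\qquad|\nabla U|\le C\sum_\ell\ell^{d-1-s},\qquad|\nabla^2U|\le C/r.
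\]
This concludes in setting (B). In setting (R), for a unit vector $e$, we have $\partial_eU(x)=r^{-1}(U(x+re)-U(x))+O(1)=r^{-1}(u(x+re)-u(x))+O(1)$, which is bounded.
\end{proof}

\section{Control of small scale interactions}
In this section, constants depend only on $d$ and $s$. For $s\ge1$ and integers $1\le a\le n$ we have
\begin{equation}\label{sum}
\sum_{q=1}^aq^{1-s}\le Ca^{2-s}\Lambda(n).
\end{equation}

\subsection{The optimal cluster decomposition}
Assume $s\ge1$. We are given the following data.
\begin{itemize}
\item Points $x_1,\dots,x_N$, with at most $n$ of them in any closed ball of radius $20$.
\item Centers $(p_k)$, such that every closed unit ball contains at least one and at most $C$ of them.
\item Numbers $c_k\in\R$ and $w_k>0$ such that
\begin{equation}\label{slow}
w_l\le2w_k\quad\text{and}\quad|c_k-c_l|\le84w_k\qquad\text{whenever }|p_k-p_l|\le21 .
\end{equation}
\end{itemize}
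Let $\lambda=\delta/n$, where $\delta=\delta(d,s)>0$ will be small.

A \emph{decomposition} assigns to each $i$ a label $k(i)$ with $|x_i-p_{k(i)}|\le20$. It also assigns to each pair $i,j$ with the same label a vector $\tau_{ij}=-\tau_{ji}\in[-1,1]^d$. We call $A_k=\{i:k(i)=k\}$ a \emph{cell} and write $n_k=|A_k|\le n$. We define
\begin{equation}\label{J}
\xi_i:=x_i-p_{k(i)}-\lambda\sum_{j\in A_{k(i)}}\tau_{ij},\qquad
J:=\sum_k\Big(c_kn_k-w_k\sum_{i\in A_k}|\xi_i|^2+w_kP(n_k)\Big),
\end{equation}
where $P(a)=n(a/n)^{1+1/s}$. The vectors $\tau_{ij}$ let a tight group contract to a point, and the convex reward $P$ discourages cutting it between two cells. Note that $|\xi_i|\le21$. On $(0,n]$ we have $0\le P(a)\le a$ and $0\le P'\le2$, while $P''$ is nonincreasing and
\begin{equation}\label{P}
P''(a)\ge\frac1s\,n^{-1/s}a^{1/s-1}\ge\frac1{sn}.
\end{equation}
By compactness, $J$ has a maximizer.

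\begin{lem}\label{cluster}
If $\delta$ is small enough, every maximizer has the following properties.

\emph{(i)} $|x_i-p_{k(i)}|\le10$ for all $i$.

\emph{(ii)} The vectors $\zeta_i=w_{k(i)}\xi_i$ satisfy $\zeta_i=\zeta_j$ whenever $x_i=x_j$, and
\[
\sum_{i,j:\ 0<|x_i-x_j|\le1}\frac{|\zeta_i-\zeta_j|}{|x_i-x_j|^s}\le Cn\Lambda(n)\sum_kw_kn_k .
\]
\end{lem}

\begin{proof}
\textbf{Step 1: Pairs in the same cell.}
Fix a cell, with $a$ particles, and one coordinate direction. In this step only, $x_i,\xi_i,\tau_{ij}$ denote the components in that direction. The derivative of $\sum|\xi_l|^2$ with respect to $\tau_{ij}=-\tau_{ji}$ is $-2\lambda(\xi_i-\xi_j)$. By maximality,
\begin{equation}\label{sign}
\xi_i>\xi_j\quad\Longrightarrow\quad\tau_{ij}=1 .
\end{equation}
Suppose $\xi_i>\xi_j$. Every $l$ in the cell satisfies $\xi_l<\xi_i$ or $\xi_l>\xi_j$, so $\tau_{il}\ge\tau_{jl}$. Therefore
\begin{equation}\label{contr}
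x_i-x_j\ge\xi_i-\xi_j>0 .
\end{equation}
In particular $\xi_i$ is a nondecreasing function of $x_i$.

Number the particles so that $x_1\le\dots\le x_a$, and suppose again that $\xi_i>\xi_j$. Choose $m$ with $j\le m<i$ and $\xi_m<\xi_{m+1}$. Let $S=\{m+1,\dots,i\}$ and $S'=\{j,\dots,m\}$. By \eqref{sign} and antisymmetry, the average of $\sum_l\tau_{i'l}$ over $i'\in S$ is at least $m-(a-m-|S|)$. Its average over $i'\in S'$ is at most $(m-|S'|)-(a-m)$. The average of $\xi$ is larger on $S$ than on $S'$, so \eqref{J} yields
\[
x_i-x_j\ge\lambda(|S|+|S'|)\ge\lambda(i-j).
\]
With \eqref{contr} and $s\ge1$, we get $(\xi_i-\xi_j)(x_i-x_j)^{-s}\le(\lambda(i-j))^{1-s}$. By \eqref{sum}, the sum over such pairs is at most $a\lambda^{1-s}\sum_{q\le n}q^{1-s}\le Can\Lambda(n)$. A Euclidean distance dominates each of its components. Summing over the directions and the cells thus proves (ii) for pairs in the same cell.

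\textbf{Step 2: Moving particles to another cell.}
We return to vector notation and define
\[
\psi_k(x):=\min_{(\tau_j)\in([-1,1]^d)^{A_k}}\Big\{\Big|x-p_k-\lambda\sum_{j\in A_k}\tau_j\Big|^2+2\lambda\sum_{j\in A_k}\xi_j\cdot\tau_j\Big\}.
\]
On $\overline B(p_k,20)$, this function is $C$-Lipschitz and
\begin{equation}\label{psi}
|x-p_k|^2-C\delta\le\psi_k(x)\le|x-p_k|^2 ,
\end{equation}
with $C$ independent of $\delta$. Let $h_k=c_k-w_k\psi_k+w_kP'(n_k)$. Take $k\ne l$ with $|p_k-p_l|\le21$, and a nonempty set $S\subset A_k$ whose particles lie in $\overline B(p_l,20)$. We claim that
\begin{equation}\label{transfer}
\sum_{i\in S}(h_k-h_l)(x_i)\ge\tfrac14w_kP''(n_k)|S|^2 .
\end{equation}
To see this, set $q=|S|$ and build a competitor by moving $S$ to the cell $l$.

In $A_k\setminus S$ we keep the same $\tau_{jj'}$, so that $\xi_j$ becomes $\xi_j-\lambda\sum_{i\in S}\tau_{ij}$. Expanding the squares, the new sum of squares in the cell $k$ is at most
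\[
\sum_{j\in A_k}|\xi_j|^2-\sum_{i\in S}\Big(|\xi_i|^2+2\lambda\sum_{j\in A_k}\xi_j\cdot\tau_{ij}\Big)+C\lambda q^2+d\lambda^2nq^2
\le\sum_{j\in A_k}|\xi_j|^2-\sum_{i\in S}\psi_k(x_i)+\frac{C\delta q^2}n .
\]
Here $C\lambda q^2$ accounts for the terms with $i,j\in S$.

In $A_l\cup S$ we keep $\tau$ on pairs from $A_l$ and set $\tau=0$ on pairs from $S$. For $i\in S$ we let $(\tau_{ij})_{j\in A_l}$ be a minimizer in the definition of $\psi_l(x_i)$. For $j\in A_l$, the vector $\xi_j$ becomes $\xi_j+\lambda\sum_{i\in S}\tau_{ij}$. The new sum of squares in the cell $l$ is therefore at most
\[
\sum_{j\in A_l}|\xi_j|^2+\sum_{i\in S}\psi_l(x_i)+d\lambda^2nq^2 .
\]
Finally, $P(n_l+q)\ge P(n_l)+qP'(n_l)$ and $P(n_k-q)\ge P(n_k)-qP'(n_k)+\frac12q^2P''(n_k)$. Since $w_l\le2w_k$, the change in $J$ is at least
\[
\sum_{i\in S}(h_l-h_k)(x_i)+w_kq^2\Big(\tfrac12P''(n_k)-\frac{C\delta}n\Big).
\]
This must be nonpositive. By \eqref{P}, \eqref{transfer} follows if $C\delta\le1/(4s)$.

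\textbf{Step 3: Proof of (i).}
Let $i\in A_k$ and choose $l$ with $|x_i-p_l|\le1$. We may assume $l\ne k$. Then \eqref{transfer} with $S=\{i\}$ gives $h_k(x_i)\ge h_l(x_i)$. By \eqref{slow} and \eqref{psi},
\[
w_k\big(|x_i-p_k|^2-C\delta\big)\le c_k-c_l+w_l+2w_k\le88w_k .
\]
This proves (i) for small $\delta$.

\textbf{Step 4: Pairs in different cells.}
For $k\ne l$, let $A_{kl}$ be the set of particles of $A_k$ within distance $1$ of some particle of $A_l$, and suppose it is nonempty. By (i), $|p_k-p_l|\le21$, and the particles of $A_{kl}\cup A_{lk}$ lie in the convex set $\overline B(p_k,11)\cap\overline B(p_l,11)$. On this set $h_k-h_l$ is $Cw_k$-Lipschitz.

Order $A_{kl}$ by increasing values of $h_k-h_l$, and apply \eqref{transfer} to its first $q$ elements. By \eqref{P}, the $q$-th element $i$ satisfies
\[
(h_k-h_l)(x_i)\ge cw_kn^{-1/s}\frac q{\theta_k},\qquad\text{where }\theta_k:=n_k^{1-1/s}.
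\]
In the same way, the $q'$-th element $j$ of $A_{lk}$ satisfies $(h_l-h_k)(x_j)\ge cw_ln^{-1/s}q'/\theta_l$. Adding these and using the Lipschitz bound,
\[
|x_i-x_j|\ge cn^{-1/s}\Big(\frac q{\theta_k}+\frac{q'}{\theta_l}\Big).
\]
In particular $x_i\ne x_j$. For a given $q$, at most $q\theta_l/\theta_k$ values of $q'$ satisfy $q'/\theta_l\le q/\theta_k$. By \eqref{sum}, these pairs contribute to $\sum|x_i-x_j|^{-s}$ at most
\[
Cn\,\theta_k^{s-1}\theta_l\sum_{q\le n_k}q^{1-s}\le Cn\Lambda(n)\,n_k^{1/s}n_l^{1-1/s}\le Cn\Lambda(n)(n_k+n_l).
\]
The remaining pairs are treated symmetrically. We have $|\zeta_i-\zeta_j|\le Cw_k$, the weights $w_k$ and $w_l$ are comparable, and each $k$ has boundedly many neighbors $l$. Summing over $k,l$ completes the proof of (ii).
\end{proof}

\subsection{The transport estimate}
The next result says that antisymmetric short-range forces cannot move mass far, no matter how close the particles come.

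\begin{prop}\label{small}
Let $s\ge0$, $\rho>0$ and $I=[t_0,t_1]$. Let $b(t,x)$ be continuous and Lipschitz in $x$, with $|I|\,\|\nabla b\|_{L^\infty}\le\frac12$, and let $\Theta_t$ be its flow starting at $t_0$. Consider absolutely continuous paths such that, a.e.\ in $I$,
\begin{equation}\label{split}
\dot x_i=b(t,x_i)+e_i+\frac1N\sum_{j\ne i}g_{ij},\qquad|e_i|\le E,\qquad g_{ij}=-g_{ji},
\end{equation}
with $|g_{ij}|\le B|x_i-x_j|^{-s}\mathbf 1_{|x_i-x_j|\le\rho}$ whenever $x_i\ne x_j$. Suppose that at all times each closed ball of radius $20\rho$ contains at most $n$ particles.

Let $\phi$ be Lipschitz with $|\nabla\phi|\le w$, where $w>0$ satisfies $w(x)\le2w(y)$ for $|x-y|\le50\rho$. Then, with $y_i(t)=\Theta_t^{-1}(x_i(t))$,
\[
\Big|\sum_i\phi(y_i(t_1))-\sum_i\phi(y_i(t_0))\Big|\le C\Big(\rho+|I|E+|I|\frac{Bn\Lambda(n)}{N\rho^s}\Big)\sup_{t\in I}\sum_iw(y_i(t)).
\]
\end{prop}

\begin{proof}
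By scaling we may take $\rho=1$. The case $s<1$ then follows from the case $s=1$, so assume $s\ge1$. Let $(a_k)$ enumerate the lattice $\frac1{2\sqrt d}\mathbb Z^d$, and set
\[
p_k(t)=\Theta_t(a_k),\qquad c_k=\phi(a_k),\qquad w_k=w(a_k).
\]
Since $\Theta_t$ and $\Theta_t^{-1}$ are $2$-Lipschitz, these data satisfy the hypotheses of Lemma \ref{cluster} at each time. Let $\Psi(t)$ be the maximum of $J$. In any decomposition $|y_i-a_{k(i)}|\le40$, so $w_{k(i)}\le2w(y_i)$ and $|c_{k(i)}-\phi(y_i)|\le Cw(y_i)$. Hence
\begin{equation}\label{approx}
\Big|\Psi(t)-\sum_i\phi(y_i(t))\Big|\le C\sum_iw(y_i(t)).
\end{equation}

Only finitely many centers come near the particles during $I$. By Lemma \ref{cluster}(i) and uniform continuity, a maximizer at time $t$ remains a decomposition at all times $t'$ in a neighborhood of $t$ of uniform size. Call $J_t(t')$ its value at time $t'$. Then $\Psi(t')\ge J_t(t')$, with equality at $t'=t$. Using this inequality at two nearby times, in both directions, shows that $\Psi$ is absolutely continuous. It also shows that, at a.e.\ $t$, the derivatives of $\Psi$ and $J_t$ agree:
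\[
\Psi'(t)=-2\sum_i\zeta_i\cdot\big(\dot x_i-b(t,p_{k(i)})\big).
\]
We insert \eqref{split} and use $2\sum_{i\ne j}\zeta_i\cdot g_{ij}=\sum_{i\ne j}(\zeta_i-\zeta_j)\cdot g_{ij}$. Pairs with $x_i=x_j$ drop out of this sum, and Lemma \ref{cluster}(ii) bounds the others. Therefore
\[
|\Psi'(t)|\le C\Big(\|\nabla b\|_{L^\infty}+E+\frac{Bn\Lambda(n)}N\Big)\sum_iw(y_i(t)).
\]
Integrating over $I$ and using \eqref{approx} at both ends gives the result.
\end{proof}

\section{The time-evolution of the metric}
Let $A=2^{d+3}$. We set $K(\ell,\eta)=\min(1,\ell/\eta)$ in setting (R), and $K(\ell,\eta)=\ell^{d-s}/\eta$ in setting (B).

\begin{prop}\label{evol}
Let $r\le\frac12$ be dyadic with $r\ge\max(\eta_*,\kappa)$. Let $I=[t_0,t_1]\subset[0,T]$ with $|I|\le c/L(r)$. Suppose that a $\kappa$-solution satisfies
\begin{equation}\label{boot}
\D_t(\eta)\le A(r/\eta)^\sigma\qquad\text{for }t\in I,\ \eta\in[r,1].
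\end{equation}
Then for all $\eta\in[r,1]$ and $\ep\in(0,\frac1{100}]$,
\begin{equation}\label{key}
\D_{t_1}(\eta)\le2^{d+2}\D_{t_0}(2\eta)+\frac r\eta\big(C\ep+C_\ep|I|\Gamma(r)\big)+C\int_I\sum_\ell K(\ell,\eta)\D_t(\ell)\,dt ,
\end{equation}
where $c$ and $C$ do not depend on $\ep$.
\end{prop}

\begin{proof}
\textbf{Step 1: Splitting the velocity.}
By Lemma \ref{lemD}(iv),
\begin{equation}\label{dens}
\mu_N^t(B(x,R))\le CR^d\qquad\text{for }R\ge r,\ t\in I.
\end{equation}
Define
\[
b(t,x):=\F_{>r}*\mu_N^t(x)-\tfrac1N\Fr(x,x)=U+\sum_\ell v_\ell-\tfrac1N\Fr(x,x).
\]
By Lemma \ref{lemK} and \eqref{boot}, $\|\nabla b\|_{L^\infty}\le CL(r)+C\sum_\ell(r/\ell)^\sigma\le CL(r)$. We choose $c$ so that $|I|\,\|\nabla b\|_{L^\infty}\le\frac12$.

Let $\rho=\ep r$ and $g_{ij}=\frac12(f_{ij}-f_{ji})\mathbf 1_{z_{ij}\le\rho}$. Then \eqref{split} holds with $B=C$ and
\[
e_i=\frac1N\sum_{j\ne i}\Big(f_{ij}-g_{ij}-\big((1-\chi_r)\Fs\big)(x_i,x_j)\Big).
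\]
By \eqref{rule}, the summand is at most $C$ if $z_{ij}\le\rho$, at most $C\rho^{-s}$ if $\rho<z_{ij}\le r$, and at most $C(\kappa+\kappa^2z_{ij}^{-d-1})$ if $z_{ij}>r$. Using \eqref{dens} and $\kappa\le r$, we obtain
\[
|e_i|\le Cr^d+C\ep^{-s}r^{d-s}+C\kappa+C\kappa^2/r\le C_\ep r .
\]

\textbf{Step 2: The particles.}
Let $\phi\in\T_\eta$, and let $\phi_t=\phi\circ\Theta_{t_1}\circ\Theta_t^{-1}$, where $\Theta$ is the flow of $b$ from $t_0$. Then $\partial_t\phi_t+b\cdot\nabla\phi_t=0$, and $\phi_t\in2^{d+2}\T_{2\eta}$ by Lemma \ref{lemD}(iii).

We apply Proposition \ref{small} to $\phi_{t_0}$. Since $r\ge\eta_*$, \eqref{dens} allows $n\le CNr^d$. If $\eta=1$ we take $w=2$. If $\eta<1$, then $\phi_{t_0}$ is supported in some ball $\overline B(x_0,2\eta)$, and we take $w=C\eta^{-d-1}e^{-|x-x_0|/\eta}$. This weight is admissible because $50\rho\le\eta/2$. In both cases \eqref{dens} gives $\frac1N\sum_iw(y_i(t))\le C/\eta$. Hence
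\begin{equation}\label{part}
\Big|\int\phi\,d\mu_N^{t_1}-\int\phi_{t_0}\,d\mu_N^{t_0}\Big|\le\frac r\eta\big(C\ep+C_\ep|I|\Gamma(r)\big).
\end{equation}

\textbf{Step 3: The limit.}
Since $\mu$ is a bounded density with bounded first moment, a mollification and cutoff justify testing \eqref{mf} with $\phi_t$. This gives
\begin{equation}\label{lim}
\int\phi\,d\mu^{t_1}-\int\phi_{t_0}\,d\mu^{t_0}=\int_I\int\mu\,(u-b)\cdot\nabla\phi_t\,dx\,dt .
\end{equation}
By Lemma \ref{lemK} and $N^{-1}\le r$, we have $|u-b+\sum_\ell v_\ell|\le Cr\langle x\rangle$. Moreover $\int\langle x\rangle\mu|\nabla\phi_t|\le C/\eta$. So this part of $u-b$ contributes at most $C|I|r/\eta$. For the other part,
\[
\Big|\int\mu\,v_\ell\cdot\nabla\phi_t\Big|\le\frac C\eta\|v_\ell\|_{L^\infty}\le C\frac{\ell^{d-s}}\eta\D_t(\ell).
\]
In setting (R) with $\eta<\ell\le1$, we integrate by parts instead, and bound the same integral by $\|\phi_t\|_{L^1}\|\operatorname{div}(\mu v_\ell)\|_{L^\infty}\le C\D_t(\ell)$. In all cases it is at most $CK(\ell,\eta)\D_t(\ell)$. Subtracting \eqref{lim} from the difference in \eqref{part} proves \eqref{key}.
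\end{proof}

\section{Main proof of mean-field limits}
\subsection{Proof of Theorem \ref{th4}}
\textbf{Step 1: One time step.}
Let $r$ be as in Proposition \ref{evol}, and suppose that $\mu_N^{t_0}$ is close at scale $r$. The function
\[
X(t)=\sup_{\eta\in[r,1]}(\eta/r)^\sigma\D_t(\eta)
\]
satisfies $X(t_0)\le1$. It is continuous, because $\T_\eta\subset r^{-d-1}\T_1$ for $\eta\ge r$. In both settings, summing over the dyadic scales gives
\[
\sum_\ell K(\ell,\eta)(r/\ell)^\sigma\le CL(r)(r/\eta)^\sigma .
\]
So, as long as $X\le A$ and $t-t_0\le c/L(r)$, \eqref{key} yields
\[
X(t)\le2^{d+2}+C\ep+C_\ep(t-t_0)\Gamma(r).
\]
Fix $\ep$ with $C\ep\le1$. For $t-t_0\le c_1/\Gamma(r)$, with $c_1$ small, the right-hand side is at most $2^{d+2}+2<A$. By continuity, $X\le A$ on this whole interval. Since $\sigma\ge\frac12$, the solution is close at scale $A^2r$ there.

\textbf{Step 2: Iteration.}
Take a dyadic $\bar r\in[r_0,2r_0)$ and let $r_k=A^{2k}\bar r$ for $k\ge1$. Given $r\in[2A^2r_0,1]$, let $m\ge1$ be the largest integer with $r_m\le r$. Applying Step 1 successively at the scales $\bar r,r_1,\dots,r_{m-1}$ shows that the solution is close at scale $r_m$, hence at scale $r$, for
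\[
t\le\frac{c_1}{\Gamma(\bar r)}+\sum_{k=1}^{m-1}\frac{c_1}{\Gamma(r_k)} .
\]
The function $\Gamma$ takes comparable values at comparable scales in $[\eta_*,1]$. So this time is at least $c\int_{r_0}^{r_m}d\ell/(\ell\Gamma(\ell))$. As $r_m\ge r/A^2$, the theorem follows. \qed

\subsection{Improving the rate}
Once the scale is under control, \eqref{key} is a linear inequality, and the exponent $\frac12$ can be raised.

\begin{lem}\label{rate}
In setting (R), let $r$ be as in Proposition \ref{evol}, and suppose that the solution is close at scale $r$ on $[0,T]$. Suppose also that, for some $\beta\ge0$,
\[
\D_0(\eta)\le C\frac r\eta\log\frac{2\eta}r+C\beta\qquad\text{for }\eta\in[r,1].
\]
Then for all $\theta\in(0,\frac12]$, $t\le T$ and $\eta\in[r,1]$,
\[
\D_t(\eta)\le e^{C/\theta}\,\Gamma(r)\,m(\eta),\qquad m(\eta):=(r/\eta)^{1-\theta}+\beta\eta^{-\theta}.
\]
\end{lem}
\begin{proof}
Summing geometric series gives $\sum_\ell\min(1,\ell/\eta)m(\ell)\le\frac C\theta m(\eta)$. Let $Y(t)=\sup_{\eta\in[r,1]}\D_t(\eta)/m(\eta)$, so that $Y(0)\le C/\theta$. On any interval of length at most $c$, \eqref{key} with $\ep=\frac1{100}$ gives
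\[
Y(t_1)\le CY(t_0)+C\Gamma(r)+\frac C\theta\int_{t_0}^{t_1}Y(t)\,dt .
\]
We conclude by Gronwall's lemma on boundedly many consecutive intervals.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Here $\Gamma(\ell)\le C\log(2\ell/\eta_*)$, so
\[
\int_{r_0}^{R}\frac{d\ell}{\ell\,\Gamma(\ell)}\ge c\log\frac{\log(2R/\eta_*)}{\log(2r_0/\eta_*)} .
\]
Theorem \ref{th4} therefore applies on all of $[0,T]$ with $r=\eta_*(2r_0/\eta_*)^C$, for $C$ large, provided $r\le1$. If $\ep_0$ is small and $N$ is large, then $r\le N^{-1/4}$. This proves (i).

Under \eqref{NSdata}, Lemma \ref{data}(i) shows that (i) applies with $r_0=C\eta_*$. The solution is then close on $[0,T]$ at a dyadic scale $r\le C\eta_*$, for which $\Gamma(r)\le C$. We apply Lemma \ref{rate} with $\beta=\eta_*^{2/3}$. For $\eta\le\eta_*^{1/3}$ we have $\beta\eta^{-\theta}\le(\eta_*/\eta)^{1-\theta}$. Hence
\[
\D_t(\eta)\le e^{C/\theta}(\eta_*/\eta)^{1-\theta}\qquad\text{for }\eta\in[r,\eta_*^{1/3}].
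\]
By Lemma \ref{lemD}(i), this extends to $\eta\in[\eta_*,r]$. Choosing $\theta=\frac12(1+\log(\eta/\eta_*))^{-1/2}$ and using Lemma \ref{lemD}(ii) proves (ii). \qed

\subsection{Proof of Theorem \ref{th2}}
We work in setting (B) and let $W=W_1(\mu_N^0,\mu^0)$. The balls $B(x_i(0),c\eta_*)$ carry at most half the mass of $\mu^0$, so $W\ge c\eta_*/2$. Thus
\[
r_0:=W^{1/(d+1)}+\kappa+\eta_*\le C(W+\kappa)^{1/(d+1)}.
\]
For $\eta\in[r_0,1]$, Lemma \ref{lemD}(i) gives $\D_0(\eta)\le W\eta^{-d-1}\le r_0/\eta$. Since $s<2$, we have $\Gamma(\ell)\le C\log(2/\ell)$. By Theorem \ref{th4}, the solution is close on $[0,T]$ at the scale $r=Cr_0^{\alpha'}$ with $\alpha'=e^{-CT}$, provided $r\le1$. In particular $\D_t(1)\le r$. \qed

\subsection{Proof of Theorem \ref{th3}}
By Lemma \ref{data}(ii), with probability tending to $1$ we have $\D_0(\eta)\le r_0/\eta$ for $\eta\in[r_0,1]$, where $r_0=C(\log N/N)^{1/d}$.

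If $s<d-1$, then $\ell^{d-1-s}\Lambda(N\ell^d)\to0$ uniformly for $\ell\in[r_0,C'r_0]$, for any fixed $C'$. So $\Gamma\le2$ in that range for large $N$. Theorem \ref{th4} in setting (B) gives $\D_t(1)\le Cr_0$ on $[0,T]$.

If $d=3$ and $s=2$, Theorem \ref{th1}(i) gives closeness at a dyadic scale $r\le\eta_*(\log N)^C$. We conclude by Lemma \ref{rate} with $\beta=0$, $\eta=1$ and $\theta=(\log N)^{-1/2}$. \qed

\section{Counterexamples}
\subsection{Proof of Theorem \ref{th5}}
Choose $M$ points whose empirical measure tends to $\mu^0$ in $W_1$ as $M\to\infty$. Replace each of them by a group of $n=\lceil e^{M^3}\rceil$ points lying on a segment through it, parallel to $e_1$ and of length $1/M$. We take all $N=Mn$ points distinct. Then $W_1(\mu_N^0,\mu^0)\to0$.

The energy $\sum_{i\ne j}|x_i-x_j|^{1-s}$ is nonincreasing along \eqref{ode}, so the solution is classical and global. Each group stays on its line. Let $a_i=x_i\cdot e_1$, $\varphi(a)=\sqrt{1+a^2}$ and $V(t)=\frac1N\sum_i\varphi(a_i)$. Then
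\[
V'=\frac1{2N^2}\sum_{i\ne j}\frac{(\varphi'(a_i)-\varphi'(a_j))(a_i-a_j)}{|x_i-x_j|^{s+1}},
\]
and every term is nonnegative.

Suppose $V(t)\le R$. At each earlier time, half of the particles satisfy $|a_i|\le2R$. So some group has $n'\ge n/2$ such particles, say $a_1<\dots<a_{n'}$. Since $s\ge2$, each pair among them contributes at least $c_R|a_i-a_j|^{-1}$ to the sum. We have $\sum_i(a_{i+q}-a_i)\le4Rq$, so the Cauchy--Schwarz inequality gives
\[
\sum_{q\le n'/2}\sum_{i\le n'-q}\frac1{a_{i+q}-a_i}\ge\sum_{q\le n'/2}\frac{(n'-q)^2}{4Rq}\ge c_Rn^2\log n .
\]
Thus $V'\ge c_RM^{-2}\log n\ge c_RM$ on $[0,t]$, and $R\ge c_RMt$. For fixed $R$ and $t>0$, this is false when $M$ is large. \qed

\subsection{Proof of Theorem \ref{th6}}
\textbf{Step 1: The data.}
Take a probability density $\mu\in C_c^\infty$ with $\mu\le1$, and $\mu=1$ on $Q=[0,\frac12]^d$. Cover its support by a fixed large cube, divided into dyadic cubes $Q_1,Q_2,\dots$ of side $\eta_*$. Number them so that consecutive ones share a face, and let $z_j$ be their centers. Set $S_j=N\mu(Q_1\cup\dots\cup Q_j)$, and place $\lfloor S_j\rfloor-\lfloor S_{j-1}\rfloor\in\{0,1\}$ particles at $z_j$. Each $Q_j\subset Q$ receives exactly one particle. Summation by parts gives
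\[
\int\phi\,d(\mu_N^0-\mu)=\frac1N\sum_j(S_j-\lfloor S_j\rfloor)\big(\phi(z_{j+1})-\phi(z_j)\big)+\sum_j\int_{Q_j}(\phi(z_j)-\phi)\,d\mu .
\]
This yields $\D_0(\eta)\le C\eta_*/\eta$ for $\eta\in[\eta_*,1]$. Taking $\phi=\Phi^\eta(x-\cdot)$, it also yields \eqref{NSdata}.

Now move the particles of each dyadic subcube of $Q$ of side $r_0$ to its center. This changes nothing if $r_0=\eta_*$. In general it gives $\D_0(\eta)\le Cr_0/\eta$ for $\eta\in[r_0,1]$.

\textbf{Step 2: Dilating a chain.}
Consider $m$ particles $x_q=x_0+h(t)(q-\frac{m+1}2)e$, for $1\le q\le m$, with $|e|=1$ and $0\le h\le\eta_*$. Set
\[
f_{q+1,q}=-f_{q,q+1}=\tfrac12N\dot h\,q(m-q)\,e,
\]
and let all other forces vanish. Then $\frac1N\sum_jf_{qj}=\dot h(q-\frac{m+1}2)e=\dot x_q$. If $Nm^2h^s|\dot h|\le1$, then $|f_{q+1,q}|\le h^{-s}$, so \eqref{rule} holds with $\kappa=\eta_*$. The spacing can therefore pass from $0$ to $h_1\le\eta_*$, or back, in time $Nm^2h_1^{s+1}$, along an absolutely continuous path.

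\textbf{Step 3: Merging.}
Take two points at distance $\ell\ge\eta_*$, each occupied by $m\ge N\ell^d$ particles. Dilate both groups along the line joining them, up to the spacing $\ell/m\le\eta_*$. They now form one equally spaced chain of $2m$ particles, which we contract to its midpoint. This takes a time at most
\[
5N\ell^{s+1}m^{1-s}\le5N^{2-s}\ell^{-a},\qquad a:=(d-1)(s-1)-2>0 .
\]
Doing this in the $d$ coordinate directions in turn merges the $2^d$ groups of a dyadic cube of side $2\ell$ at its center. We treat all such cubes in $Q$ simultaneously, for $\ell=r_0,2r_0,\dots,\frac14$. The total time is at most
\[
CN^{2-s}r_0^{-a}=\frac C{r_0^{d-1-s}\Lambda(Nr_0^d)} .
\]
From then on all particles stay at rest. The measure $\mu_N^t$ has an atom of mass $2^{-d}$, whereas $\mu\le1$. Hence $W_1(\mu_N^t,\mu)\ge c$. \qed

\appendix
\section{Estimates on the initial data}
\begin{lem}\label{data}
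Let $\mu^0$ be a bounded probability density with finite first moment.

\emph{(i)} If \eqref{NSdata} holds, then $\D_0(\eta)\le C\frac{\eta_*}\eta\log\frac{2\eta}{\eta_*}+C\eta_*^{2/3}$ for $\eta\in[\eta_*,1]$.

\emph{(ii)} Let $d\ge3$, let $\mu^0$ have a finite second moment, and let the $x_i(0)$ be independent with law $\mu^0$. Let $r_*$ be a dyadic number comparable to $(\log N/N)^{1/d}$. With probability tending to $1$, $\D_0(\eta)\le Cr_*/\eta$ for all $\eta\in[r_*,1]$.
\end{lem}
\begin{proof}
(i) Let $\phi\in\T_\eta$, normalized by $\phi(0)=0$ if $\eta=1$. Let $\ell_j=2^j\eta_*$, and let $m$ be the largest integer with $\ell_m\le\min(\eta,\eta_*^{1/3})$. By the semigroup property,
\[
\phi=(\phi-\Phi^{\eta_*}\star\phi)+\sum_{j<m}\Phi^{\ell_j}\star\big(\phi-\Phi^{\sqrt3\ell_j}\star\phi\big)+\Phi^{\ell_m}\star\phi .
\]
We integrate each term against $\omega^0$. The first is bounded by $C\eta_*\eta^{-d-1}e^{-|x-x_0|/\eta}$ for some $x_0$, or by $C\eta_*$ if $\eta=1$. By \eqref{NSdata}, balls of radius $\eta_*$ have $\mu_N^0$-mass at most $C\eta_*^d$, so this term contributes at most $C\eta_*/\eta$. Next, $\int\langle x\rangle^{-\gamma}|\phi-\Phi^{\sqrt3\ell_j}\star\phi|\le C\ell_j/\eta$, so by \eqref{NSdata} each term of the sum contributes at most $C\eta_*/\eta$. Finally $\int\langle x\rangle^{-\gamma}|\phi|\le C$, so the last term contributes at most $C\eta_*/\ell_m\le C\eta_*/\eta+C\eta_*^{2/3}$.

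(ii) By \cite[Theorem 1]{FG}, for $d\ge3$ and a finite second moment, $\mathbb E\,W_1(\mu_N^0,\mu^0)\le CN^{-1/d}$. Markov's inequality then settles the case $\eta=1$.

For a dyadic cube $Q$ of side $\ell\in[r_*,1]$, Bernstein's inequality gives
\begin{equation}\label{cube}
|\omega^0(Q)|\le C\ell^d(r_*/\ell)^{d/2}
\end{equation}
with probability at least $1-2N^{-d-2}$. At most $CN^{d+1}$ such cubes meet $B(0,N)$. The complement of this ball has $\mu^0$-mass at most $CN^{-2}$, and contains no particle with probability at least $1-C/N$. So, with probability at least $1-C/N$, \eqref{cube} holds for all these cubes and for those outside the ball.

Let $\phi\in\T_\eta$ with $r_*\le\eta<1$. Let $E_\ell\phi$ be its average on dyadic cubes of side $\ell$, and let $\ell_1$ be the largest dyadic number not exceeding $\eta$. Write
\[
\phi=(\phi-E_{r_*}\phi)+\sum_{r_*\le\ell<\ell_1}(E_\ell\phi-E_{2\ell}\phi)+E_{\ell_1}\phi .
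\]
We have $\|E_\ell\phi-E_{2\ell}\phi\|_{L^1}\le C\ell/\eta$ and $\|E_{\ell_1}\phi\|_{L^1}\le C$. The first term is at most $Cr_*\eta^{-d-1}$ and is supported in a ball of radius $C\eta$. By \eqref{cube}, and since $d\ge3$,
\[
\Big|\int\phi\,d\omega^0\Big|\le C\frac{r_*}\eta+C\sum_{r_*\le\ell\le\ell_1}\frac\ell\eta\Big(\frac{r_*}\ell\Big)^{d/2}\le C\frac{r_*}\eta .\qedhere
\]
\end{proof}

\end{document}
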